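# Complemented subspaces of $L_p$ are as hard to classify as all separable Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$. We prove, without the continuum hypothesis, that $L_p(0,1)$ has continuum many pairwise non-isomorphic complemented subspaces. More strongly, isomorphism between complemented subspaces of $L_p$ is a complete analytic equivalence relation, and complemented embeddability between them realizes every analytic quasi-order. All the examples are spanned by subsequences of one explicit unconditional basic sequence. As a consequence, $L(L_p)$ has $2^{2^{\aleph_0}}$ closed ideals generated by projections.

## 1. Introduction

Throughout, $L_p=L_p(0,1)$ with $1<p<\infty$ and $p\neq 2$. Scalars may be real or complex. We write $X\le_c Y$ if $X$ is isomorphic to a complemented subspace of $Y$. Equivalently, the identity of $X$ factors through $Y$.

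### Previous results

Describing the complemented subspaces of $L_p$ up to isomorphism is a classical problem. The elementary infinite-dimensional examples are $\ell_p$, $\ell_2$, $\ell_p\oplus\ell_2$, $\ell_p(\ell_2)$ and $L_p$. Rosenthal [R] found further ones, notably the space $X_p$. Schechtman [S] obtained infinitely many by taking tensor powers of $X_p$.

In 1981 Bourgain, Rosenthal and Schechtman [BRS] constructed $\aleph_1$ non-isomorphic examples. These form a well-ordered chain under $\le_c$, and Alspach [A] determined their isomorphism classes. See [KMS] for a recent account and for extensions to other function spaces.

There are at most $2^{\aleph_0}$ complemented subspaces. To my knowledge, $\aleph_1$ has remained the best lower bound for the number of their isomorphism classes. Johnson and Schechtman [JS] solved the related counting problem for closed ideals, showing that the algebra $L(L_p)$ has $2^{2^{\aleph_0}}$ of them. They remark: "Unfortunately, we do not produce any new complemented subspaces of $L_p$."

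Borel reducibility measures a classification problem more finely than the number of classes does. Ferenczi, Louveau and Rosendal [FLR] proved that isomorphism between arbitrary separable Banach spaces is a *complete* analytic equivalence relation: every analytic equivalence relation is Borel reducible to it. Their construction uses the spaces $\ell_q$ for a continuum of exponents $q$, and does not yield complemented subspaces of $L_p$.

### New results

A quasi-order is a reflexive and transitive relation. We identify the power set of $\mathbb N$ with the Cantor set $2^{\mathbb N}$.

**Theorem 1.** *Let $1<p<\infty$, $p\ne2$. There is an unconditional basic sequence $(g_n)$ in $L_p$, with complemented closed span, that has the following property. For every analytic quasi-order $\preceq$ on $2^{\mathbb N}$ there is a continuous map $x\mapsto A_x\subseteq\mathbb N$ such that the complemented subspaces $E_x=\overline{\operatorname{span}}\{g_n:n\in A_x\}$ satisfy*
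$$E_x\le_c E_y\iff x\preceq y,\qquad\qquad E_x\cong E_y\iff x\preceq y\ \text{ and }\ y\preceq x .$$

**Corollary 2.** *There are exactly $2^{\aleph_0}$ isomorphism classes of complemented subspaces of $L_p$. Under $\le_c$ they contain an antichain of cardinality $2^{\aleph_0}$ and a chain ordered like $\mathbb R$.*

**Corollary 3.** *Every analytic equivalence relation is Borel reducible to isomorphism between complemented subspaces of $L_p$. In particular, there is a Borel map $\Phi$ assigning to each separable Banach space $X$ a complemented subspace $\Phi(X)$ of $L_p$, with an unconditional basis, such that*
$$X\cong Y\iff\Phi(X)\cong\Phi(Y).$$

Here separable Banach spaces are coded, as usual, by the closed subspaces of $C[0,1]$, and families of subspaces carry the Effros Borel structure [B]. The next corollary strengthens the count in [JS].

**Corollary 4.** *The algebra $L(L_p)$ has exactly $2^{2^{\aleph_0}}$ closed ideals that are generated by projections.*

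All our spaces are isomorphic to complemented subspaces of $X_p\otimes X_p$. For $p>2$ they embed into $\ell_p(\ell_2)$.

### The method

For $p>2$ we use spaces of matrices whose norm has four weighted parts, coming from the whole matrix, its rows, its columns and its entries. These are norms given by partitions and weights in the sense of Alspach and Tong [AT].

In $X_p\otimes X_p$, an entry in a row of weight $a$ and a column of weight $b$ has weight $ab$. Averaging over many rows then turns a large row weight into any smaller one, so the space does not remember which weights were used. We give the entry the weight $a^2b$ instead. The space is still complemented in $L_p$. But averaging rows now leaves the entries too heavy, and a complemented embedding must preserve large row weights up to a bounded factor (Proposition 7).

Row weights can therefore serve as labels, and the columns record which labels occur together. We use this to encode the branches of a tree.

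The two substantial results we quote are Rosenthal's theorem on independent random variables and the Louveau–Rosendal normal form for analytic quasi-orders. Both are stated below. Our use of the normal form follows the scheme of [FLR].

**Convention.** In Sections 2–5 we fix $2<p<\infty$ and put
$$s=\frac p2,\qquad r=\frac p{p-2},\qquad\text{so that}\quad \frac1r+\frac1s=1 .$$

## 2. The spaces

A *pattern* $G$ consists of:

- countable sets $\mathcal R$ of *rows* and $\mathcal C$ of *columns*;
- a set $\Gamma\subseteq\mathcal R\times\mathcal C$ of *entries*, with only finitely many entries in each column;
- weights $a_\rho\ge1$ for $\rho\in\mathcal R$ and $b_\kappa\ge1$ for $\kappa\in\mathcal C$, where each $a_\rho^{\,r}$ is an integer.

We say that $\rho$ and $\kappa$ *meet* if $(\rho,\kappa)\in\Gamma$. The set of *cells* is the disjoint union
$$\mathcal Q=\{*\}\sqcup\mathcal R\sqcup\mathcal C\sqcup\Gamma .$$
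Each cell stands for a set of entries. The cell $*$ stands for all of $\Gamma$, a row or column for the entries in it, and an entry for itself. The weights of the cells are
$$w_*=1,\qquad w_\rho=a_\rho,\qquad w_\kappa=b_\kappa,\qquad w_{(\rho,\kappa)}=a_\rho^2\,b_\kappa .$$
For a scalar function $z$ on $\Gamma$ define
$$(\sigma z)(Q)=w_Q\sum_{\gamma\in Q}|z(\gamma)|^2\quad(Q\in\mathcal Q),\qquad\qquad \|z\|=\|\sigma z\|_{\ell_s(\mathcal Q)}^{1/2}.$$

Let $Z(G)$ be the space of all $z$ with $\|z\|<\infty$. It is isometric to a closed subspace of $\ell_p(\ell_2)$, so it is reflexive. The unit vectors $(e_\gamma)_{\gamma\in\Gamma}$ form a $1$-unconditional basis.

We shall use Khintchine's inequality in Hilbert space. There is $B=B_p\geq 1$ such that, for independent random signs $\varepsilon_k$ and vectors $h_k$ in a Hilbert space,
$$\Big(\sum\|h_k\|^2\Big)^{s}\le\mathbb E\Big\|\sum\varepsilon_kh_k\Big\|^p\le B^p\Big(\sum\|h_k\|^2\Big)^{s}.\tag{1}$$

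**Rosenthal's theorem** [R]. *Let $(\xi_k)$ be independent symmetric random variables on $(0,1)$, each taking at most three values, with $\|\xi_k\|_2=1$ and $\|\xi_k\|_p^2=\alpha_k$. Then the orthogonal projection onto their closed span is bounded on $L_p$. Moreover, with constants depending only on $p$,*
$$\mathbb E\Big|\sum c_k\xi_k\Big|^p\asymp\Big(\sum|c_k|^2\Big)^s+\sum\big(\alpha_k|c_k|^2\big)^s.\tag{2}$$

Any values $\alpha_k\ge1$ can occur: take $\mathbb P(\xi_k\ne0)=\alpha_k^{-r}$. Estimate (2) also holds for coefficients $c_k$ in a Hilbert space. Indeed, by symmetry and (1), its left side is then equivalent to $\mathbb E(\sum\xi_k^2\|c_k\|^2)^s$, which depends only on the norms of the $c_k$.

**Proposition 5.** *For every pattern $G$ we have $Z(G)\le_c L_p$.*

*Proof.* We first recall the tensor product construction of [S]. Take two sequences $(\xi_k)$ and $(\eta_l)$ as in Rosenthal's theorem, with parameters $(\alpha_k)$ and $(\beta_l)$. By Fubini's theorem the tensor product of the two projections is bounded. Hence the functions $\xi_k\otimes\eta_l$ span a complemented subspace of $L_p((0,1)^2)\cong L_p$.

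Apply (2) in the second variable, and then its scalar and Hilbert-valued forms in the first. For every finitely supported matrix $c$ this gives
$$\begin{aligned}
\Big\|\sum c_{kl}\,\xi_k\otimes\eta_l\Big\|_p^p
&\asymp \mathbb E\Big(\sum_l\Big|\sum_kc_{kl}\xi_k\Big|^2\Big)^s+\sum_l\beta_l^s\,\mathbb E\Big|\sum_kc_{kl}\xi_k\Big|^p\\
&\asymp\Big(\sum_{k,l}|c_{kl}|^2\Big)^s+\sum_k\Big(\alpha_k\sum_l|c_{kl}|^2\Big)^s\\
&\qquad+\sum_l\Big(\beta_l\sum_k|c_{kl}|^2\Big)^s+\sum_{k,l}\big(\alpha_k\beta_l|c_{kl}|^2\big)^s .
\end{aligned}$$
Let $W$ be the space of matrices for which $\|c\|_W^p$ is the last expression. Then $W\le_cL_p$. The norm of $W$ has the same form as that of $Z(G)$, except that the weight of an entry is the product of the weights of its row and column.

We now choose $W$ so that $Z(G)\le_cW$. Put $m_\rho=a_\rho^r$. Let $M_\kappa$ be the product of the integers $m_\rho$ over the finitely many rows meeting $\kappa$. Give $W$

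- rows $(\rho,k)$, for $\rho\in\mathcal R$ and $k\in\mathbb Z/m_\rho$, of weight $a_\rho m_\rho^{1/r}=a_\rho^2$;
- columns $(\kappa,l)$, for $\kappa\in\mathcal C$ and $l\in\mathbb Z/M_\kappa$, of weight $b_\kappa M_\kappa^{1/r}$.

For $\gamma=(\rho,\kappa)\in\Gamma$ let
$$S_\gamma=\big\{\big((\rho,\,l\bmod m_\rho),(\kappa,l)\big):l\in\mathbb Z/M_\kappa\big\}.$$
These are disjoint sets of entries of $W$. Define
$$\iota z=\sum_\gamma z(\gamma)\,|S_\gamma|^{-1/2}\,1_{S_\gamma},\qquad (\Pi c)(\gamma)=|S_\gamma|^{-1/2}\sum_{\omega\in S_\gamma}c(\omega).$$
Then $\Pi\iota$ is the identity. It remains to show that $\iota$ and $\Pi$ are contractions.

To the cells $Q=*,\ \rho,\ \kappa,\ \gamma$ of $G$ associate, respectively, the following families $\mathcal D(Q)$ of cells of $W$: the whole matrix, the rows $(\rho,k)$, the columns $(\kappa,l)$, and the entries in $S_\gamma$. These families are pairwise disjoint. If $n_Q=|\mathcal D(Q)|$, then in all four cases every cell in $\mathcal D(Q)$ has weight $w_Qn_Q^{1/r}$.

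For $Q'\in\mathcal D(Q)$ we have $\|1_{Q'}\iota z\|_2^2=n_Q^{-1}\|1_Qz\|_2^2$. So the contribution of $\mathcal D(Q)$ to $\|\iota z\|_W^p$ is
$$n_Q\big(w_Qn_Q^{1/r-1}\|1_Qz\|_2^2\big)^s=(\sigma z)(Q)^s.$$
All other cells of $W$ contribute zero. Thus $\iota$ is an isometry.

Finally, the Cauchy–Schwarz inequality gives $|(\Pi c)(\gamma)|\le\|1_{S_\gamma}c\|_2$. By Hölder's inequality,
$$(\sigma\Pi c)(Q)^s\le\Big(w_Q\sum_{Q'\in\mathcal D(Q)}\|1_{Q'}c\|_2^2\Big)^s\le\sum_{Q'\in\mathcal D(Q)}\big(w_Qn_Q^{1/r}\|1_{Q'}c\|_2^2\big)^s .$$
Summing over $Q$ gives $\|\Pi c\|\le\|c\|_W$. ∎

After adding further variables, each of the sequences $(\xi_k)$ and $(\eta_l)$ spans Rosenthal's space $X_p$. So the proof also shows that $Z(G)\le_cX_p\otimes X_p$.

## 3. Operators into Hilbert space

Let $\langle\cdot,\cdot\rangle$ denote the pairing of $\ell_r(\mathcal Q)$ with $\ell_s(\mathcal Q)$. Part (b) of the next lemma is an instance of Maurey's factorization argument [M].

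**Lemma 6.** *Let $G$ be a pattern.*

*(a) For $z_1,\dots,z_n\in Z(G)$,*
$$\Big\|\sum\sigma z_k\Big\|_s\le\mathbb E\Big\|\sum\varepsilon_kz_k\Big\|^2\le B^2\Big\|\sum\sigma z_k\Big\|_s .$$

*(b) For every bounded operator $T$ from $Z(G)$ to a Hilbert space there is a nonnegative $t\in\ell_r(\mathcal Q)$ with $\|t\|_r\le B^2\|T\|^2$ such that*
$$\|Tz\|^2\le\langle t,\sigma z\rangle\qquad(z\in Z(G)).$$

*Proof.* (a) We have $\sum\sigma z_k=\mathbb E\,\sigma(\sum\varepsilon_kz_k)$, so the first inequality is the triangle inequality in $\ell_s$. Applying (1) in each cell gives
$$\mathbb E\Big\|\sum\varepsilon_kz_k\Big\|^p\le B^p\Big\|\sum\sigma z_k\Big\|_s^s,$$
which implies the second.

(b) Assume $T\neq0$ and put $C=B^2\|T\|^2$. By (a), every finite family $(z_k)$ satisfies
$$\sum\|Tz_k\|^2=\mathbb E\Big\|T\sum\varepsilon_kz_k\Big\|^2\le C\Big\|\sum\sigma z_k\Big\|_s .$$
Consider the set of finite sums $\sum\sigma z_k$ with $\sum\|Tz_k\|^2=1$. It is convex, and it misses the open ball of radius $1/C$ about $0$ in real $\ell_s(\mathcal Q)$. By the Hahn–Banach theorem, some $t\in\ell_r(\mathcal Q)$ with $\|t\|_r\le C$ is at least $1$ on this set. The set consists of nonnegative vectors, so we may replace $t$ by $|t|$. The conclusion follows by homogeneity. ∎

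## 4. Complemented embeddings preserve row weights

In this section $G_0$ and $G$ are patterns, and
$$U:Z(G_0)\to Z(G),\qquad V:Z(G)\to Z(G_0)$$
are bounded operators with $VU=\mathrm{Id}$ and $\|U\|=1$. The symbols $\mathcal R,\mathcal C,\Gamma,\mathcal Q$ refer to the target pattern $G$. Put
$$L=B^2\|V\|^2\ge1,\qquad D=10^4L^2 .$$

For each row or column $Q$ of $G_0$, the operator $z\mapsto w_Q^{1/2}1_QVz$ maps $Z(G)$ into a Hilbert space and has norm at most $\|V\|$. By Lemma 6(b) we can fix a nonnegative $t_Q\in\ell_r(\mathcal Q)$ such that
$$\|t_Q\|_r\le L,\qquad w_Q\,|(Vz)(\gamma)|^2\le\langle t_Q,\sigma z\rangle\quad(\gamma\in Q,\ z\in Z(G)).\tag{3}$$

For $H\subseteq\mathcal R$, let $\mathcal C(H)$ be the set of columns of $G$ that meet some row in $H$.

**Proposition 7.** *Let $\rho_1,\rho_2,\dots$ be distinct rows of $G_0$, all of the same weight $a\ge100L$. Let $\kappa_1,\kappa_2,\dots$ be distinct columns of $G_0$, all of the same weight $b\ge100L$. Suppose that each $\rho_i$ meets all but finitely many $\kappa_j$.*

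*Then there is a finite set $H$ of rows of $G$, all with weights in $[a/D,\,Da]$, such that*
$$\limsup_{j\to\infty}\big\|t_{\kappa_j}1_{\mathcal C(H)}\big\|_r\ge\frac1{10}.$$

*Proof.* Write $u_i=t_{\rho_i}$ and $v_j=t_{\kappa_j}$. Whenever $\rho_i$ meets $\kappa_j$, put
$$z_{ij}=Ue_{(\rho_i,\kappa_j)},\qquad f_{ij}=\sigma z_{ij}\in\ell_s(\mathcal Q).$$
Fix an integer $N$ with
$$N^{1/r}\ge400\,La^2b.\tag{4}$$

**Step 1: upper estimates.** Let $I,J$ be nonempty finite sets such that $\rho_i$ meets $\kappa_j$ for all $(i,j)\in I\times J$. We write $\operatorname{Av}$ for an average. Lemma 6(a), the equality $\|U\|=1$ and the definition of the norm of $Z(G_0)$ give
$$\Big\|\operatorname*{Av}_{I\times J}f_{ij}\Big\|_s\le\frac{\big\|\sum_{I\times J}e_{(\rho_i,\kappa_j)}\big\|^2}{|I||J|}\le1+\frac a{|I|^{1/r}}+\frac b{|J|^{1/r}}+\frac{a^2b}{(|I||J|)^{1/r}} .$$
Apply this to a single entry, to $N$ entries in one column, and to an $N\times N$ square. For $|I|=|J|=N$ we obtain
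$$\|f_{ij}\|_s\le4a^2b,\qquad\Big\|\operatorname*{Av}_{i\in I}f_{ij}\Big\|_s\le2b,\qquad\Big\|\operatorname*{Av}_{I\times J}f_{ij}\Big\|_s\le2.\tag{5}$$
In particular, $\operatorname{Av}_{I\times J}f_{ij}(*)\le2$.

**Step 2: choice of $I$ and $H$.** Along a subsequence, $u_i1_{\mathcal R}$ converges coordinatewise to some $u\ge0$ with $\|u\|_r\le L$. We claim that there are a set $I$ of $N$ indices and pairwise disjoint finite sets $F_i\subseteq\mathcal R$, $i\in I$, such that
$$d_i:=|u_i-u|\,1_{\mathcal R\setminus F_i}\quad\text{satisfies}\quad\|d_i\|_r\le N^{-1/r}.\tag{6}$$
This is a gliding hump argument. Let $F$ be the union of the sets already chosen. Take the next index $i$ so far along the subsequence that $\|(u_i-u)1_F\|_r\le N^{-1/r}/2$. Then take a finite $F_i\subseteq\mathcal R\setminus F$ so large that the same bound holds on $\mathcal R\setminus(F\cup F_i)$.

Define
$$H_i=\Big\{\rho\in F_i:\ a_\rho u_i(\rho)>\frac a{100}\Big\},\qquad H=\Big\{\rho\in\bigcup_{i\in I}H_i:\ a_\rho\le Da\Big\}.$$
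Since $u_i(\rho)\le L$, every $\rho\in H_i$ has $a_\rho>a/(100L)\ge a/D$. Thus $H$ is finite and its weights lie in $[a/D,Da]$.

**Step 3: choice of $J$.** Let $u_i'$ be the restriction of $u_i$ to the column cells and the entry cells. For fixed $i$, the vectors $e_{(\rho_i,\kappa_j)}$ form a bounded sequence of distinct basis vectors in a reflexive space. Hence $z_{ij}\to0$ weakly as $j\to\infty$.

Column cells and entry cells are finite sets, so $f_{ij}(Q)\to0$ for each such cell $Q$. Since $(f_{ij})_j$ is bounded in $\ell_s$, it follows that $\langle u_i',f_{ij}\rangle\to0$. Choose $j_0$ such that, for all $i\in I$ and $j\ge j_0$, the row $\rho_i$ meets $\kappa_j$ and
$$\langle u_i',f_{ij}\rangle\le a/100.\tag{7}$$

Let $J$ be any set of $N$ integers that are at least $j_0$. It suffices to prove that
$$\operatorname*{Av}_{j\in J}\|v_j1_{\mathcal C(H)}\|_r\ge\frac1{10}.\tag{8}$$

**Step 4: the lower estimate.** For $(i,j)\in I\times J$ write $z_{ij}=z_{ij}'+z_{ij}''$, where $z''_{ij}$ is the restriction of $z_{ij}$ to the rows in $H_i$. Both $\sigma z'_{ij}$ and $\sigma z''_{ij}$ are pointwise at most $f_{ij}$.

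Since $VU=\mathrm{Id}$, the values of $Vz_{ij}'$ and $Vz_{ij}''$ at $(\rho_i,\kappa_j)$ add up to $1$. The sum of their squared moduli is therefore at least $1/2$. Apply (3) to the first with $Q=\rho_i$ and to the second with $Q=\kappa_j$. This gives
$$\frac12\le\frac1a\langle u_i,\sigma z_{ij}'\rangle+\frac1b\langle v_j,\sigma z_{ij}''\rangle.\tag{9}$$
We now bound the average over $I\times J$ of each term, treating the different kinds of cells separately.

**Step 5: the first term of (9).**

- The cell $*$ contributes at most $(L/a)f_{ij}(*)$. Its average is at most $2/100$.
- The column cells and entry cells together contribute at most $1/100$, by (7).
- The rows outside $F_i$ contribute at most $a^{-1}\langle u+d_i,f_{ij}\rangle$. The vector $u$ does not depend on $i$ or $j$. So by (4), (5) and (6) the average is at most $2L/a+4abN^{-1/r}\le3/100$.
- The rows in $F_i\setminus H_i$ satisfy $a_\rho u_i(\rho)/a\le1/100$. Together they contribute at most $f_{ij}(*)/100$, whose average is at most $2/100$.
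- The rows in $H_i$ contribute nothing.

So the first term has average at most $8/100$.

**Step 6: the second term of (9).** The cell $*$ contributes at most $(L/b)f_{ij}(*)$, whose average is at most $2/100$.

Next consider the row cells and entry cells. Let $K_i\subseteq\mathcal Q$ consist of the rows in $H_i$ and the entries in those rows. The function $\sigma z_{ij}''$ vanishes on all other row and entry cells. So, by (5), the row and entry cells contribute at most $4a^2\|v_j1_{K_i}\|_r$. The sets $K_i$ are pairwise disjoint, and therefore
$$\operatorname*{Av}_{i\in I}4a^2\|v_j1_{K_i}\|_r\le4a^2N^{-1/r}\|v_j\|_r\le\frac1{100}.$$

Finally, the column cells contribute
$$\frac1b\sum_{(\rho,\kappa)\in\Gamma,\ \rho\in H_i}v_j(\kappa)\,b_\kappa\,|z_{ij}(\rho,\kappa)|^2.\tag{10}$$
If $\rho\in H_i\setminus H$, then $a_\rho>Da$ and $a_\rho u_i(\rho)>a/100$, so $a_\rho^2u_i(\rho)>Da^2/100$. The part of (10) coming from these rows is thus at most
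$$\frac{100}{Da^2b}\sum_{(\rho,\kappa)\in\Gamma}u_i(\rho)\,v_j(\kappa)\cdot a_\rho^2b_\kappa|z_{ij}(\rho,\kappa)|^2 .$$
Here the choice of entry weights is used: the factor $a_\rho^2b_\kappa|z_{ij}(\rho,\kappa)|^2$ is the value of $f_{ij}$ at the entry cell $(\rho,\kappa)$. The array $(u_i(\rho)v_j(\kappa))$ has $\ell_r$-norm at most $L^2$. By Hölder's inequality and (5), the last display is at most
$$\frac{100}{Da^2b}\cdot L^2\cdot4a^2b=\frac4{100}.$$

The rest of (10) comes from rows in $H$, and is at most $b^{-1}\langle v_j1_{\mathcal C(H)},f_{ij}\rangle$. By the middle estimate in (5), its average over $i\in I$ is at most $2\|v_j1_{\mathcal C(H)}\|_r$.

Averaging (9) and adding the bounds of Steps 5 and 6, we get
$$\frac12\le\frac{15}{100}+2\operatorname*{Av}_{j\in J}\|v_j1_{\mathcal C(H)}\|_r .$$
This proves (8). ∎

## 5. Encoding trees

Let $\mathbb N_0=\mathbb N\cup\{0\}$. Let $\mathbb T$ be the set of pairs $\tau=(\mathbf u,\mathbf m)$, where $\mathbf u$ is a finite word over $\{0,1\}$ and $\mathbf m$ is a word over $\mathbb N_0$ of the same length. We call $\mathbf u$ the *label* of the node $\tau$, and write $|\tau|$ for its length. We write $\tau'\sqsubseteq\tau$ if $\tau'$ is an initial segment of $\tau$.

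A *tree* is a nonempty set $T\subseteq\mathbb T$ that is closed under taking initial segments. Its *projection* is
$$\operatorname{pr}(T)=\big\{x\in2^{\mathbb N}:\ \text{for some }\nu\in\mathbb N_0^{\mathbb N},\ (x|n,\nu|n)\in T\text{ for all }n\big\},$$
where $x|n$ denotes the first $n$ terms of $x$.

Enumerate the finite binary words as $\mathbf u_1,\mathbf u_2,\dots$ and set $a(\mathbf u_n)=(n!)^{1/r}$. These numbers tend to infinity, and so do the ratios of consecutive ones. Hence, for every $D\geq 1$, all but finitely many words $\mathbf u$ have the property
$$a(\mathbf u)/D\le a(\mathbf v)\le D\,a(\mathbf u)\ \Longrightarrow\ \mathbf v=\mathbf u.\tag{11}$$

For a tree $T$, define a pattern $G_T$ as follows.

- The rows are the triples $(\tau,i,c)\in T\times\mathbb N\times\mathbb N$. Such a row has weight $a(\mathbf u)$, where $\mathbf u$ is the label of $\tau$.
- The columns are the triples $(\tau,b,c)\in T\times\mathbb N\times\mathbb N$. Such a column has weight $b$.
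- The row $(\tau',i,c')$ meets the column $(\tau,b,c)$ if and only if $\tau'\sqsubseteq\tau$, $i\le|\tau|$ and $c'=c$.

Each column has finitely many entries, as required. We call the first coordinate of a row or column its *node*.

Put $Z_T=Z(G_T)$. This is the subspace of $Z_{\mathbb T}$ spanned by the unit vectors of those entries whose column has its node in $T$.

**Theorem 8.** *Let $T$ and $T'$ be trees.*

*(a) $Z_T\cong Z_T\oplus Z_T$.*

*(b) If there is an injection $T\to T'$ that preserves labels and the relation $\sqsubseteq$, then $Z_T\le_cZ_{T'}$.*

*(c) If $Z_T\le_cZ_{T'}$, then $\operatorname{pr}(T)\subseteq\operatorname{pr}(T')$.*

*Proof.* (a) Split the unconditional basis according to the parity of the coordinate $c$. Each half spans an isometric copy of $Z_T$.

(b) The injection preserves lengths. It therefore induces weight-preserving injections of rows and of columns that send entries to entries. So $Z_T$ is isometric to the span of a subset of the unconditional basis of $Z_{T'}$.

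(c) Let $x\in\operatorname{pr}(T)$, and choose $\nu$ with $\tau_n:=(x|n,\nu|n)\in T$ for all $n$. Take $U,V,L,D$ and the vectors $t_Q$ as in Section 4, with $G_0=G_T$ and $G=G_{T'}$. Fix an integer $b\ge100L$, and consider the columns $\kappa_j=(\tau_j,b,1)$ of $G_T$.

Let $\mathcal K$ be the set of all chains in $T'$, that is, subsets totally ordered by $\sqsubseteq$. It is closed in $\{0,1\}^{T'}$, so it is compact and metrizable. For a column $\kappa$ of $G_{T'}$, let $\phi(\kappa)\in\mathcal K$ be the set of all initial segments of its node. Define positive measures on $\mathcal K$ by
$$\mu_j=\sum_{\kappa\in\mathcal C}t_{\kappa_j}(\kappa)^r\,\delta_{\phi(\kappa)} .$$
Their masses are at most $L^r$. So along some infinite set $\Lambda$ of indices $j$ they converge weak\* to a finite positive measure $\mu$.

For every sufficiently large $n$, we have $a(x|n)\ge100L$, and (11) holds for $\mathbf u=x|n$. Fix such an $n$. The rows $\rho_i=(\tau_n,i,1)$ all have weight $a(x|n)$, and $\rho_i$ meets $\kappa_j$ whenever $j\ge\max(n,i)$. Apply Proposition 7 to these rows and the columns $(\kappa_j)_{j\in\Lambda}$. We obtain a finite set $H^{(n)}$ of rows of $G_{T'}$. By (11), the node of every row in $H^{(n)}$ has label $x|n$.

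Let $O_n\subseteq\mathcal K$ be the set of chains containing the node of some row in $H^{(n)}$. This set is clopen, because $H^{(n)}$ is finite. If $\kappa\in\mathcal C(H^{(n)})$, then $\phi(\kappa)\in O_n$. Therefore
$$\mu(O_n)=\lim_{j\in\Lambda}\mu_j(O_n)\ge\limsup_{j\in\Lambda}\big\|t_{\kappa_j}1_{\mathcal C(H^{(n)})}\big\|_r^r\ge10^{-r}.$$

This holds for all large $n$, and $\mu$ is finite. Hence $\mu(\limsup_nO_n)\ge10^{-r}$, and some chain belongs to infinitely many $O_n$. That chain contains nodes with label $x|n$ for arbitrarily large $n$. Their initial segments form an infinite branch of $T'$ with first coordinate $x$. Thus $x\in\operatorname{pr}(T')$. ∎

Theorem 8 already gives continuum many spaces. For $x\in2^{\mathbb N}$ let
$$T[x]=\{(x|n,0^n):n\ge0\}.\tag{12}$$
Then $\operatorname{pr}(T[x])=\{x\}$, so $Z_{T[x]}\not\le_cZ_{T[y]}$ whenever $x\ne y$.

## 6. Proofs of the main results

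**The range $1<p<2$.** For such $p$, define $Z_T$ to be the dual of the space constructed above for the conjugate exponent. Then $Z_{\mathbb T}\le_cL_p$. The biorthogonal functionals form a $1$-unconditional basis of $Z_{\mathbb T}$, and $Z_T$ is spanned by the same set of entries as before.

For reflexive spaces, $X\le_cY$ is equivalent to $X^*\le_cY^*$. So Theorem 8 holds for all $1<p<\infty$, $p\ne2$. From now on $p$ is any such exponent, and we identify $Z_{\mathbb T}$ with a complemented subspace of $L_p$.

We use the following normal form. Integer words of equal length are added coordinatewise.

**The Louveau–Rosendal theorem** [LR, Theorem 2.4]. *Let $\preceq$ be an analytic quasi-order on $2^{\mathbb N}$. There is a set $S$ of triples $(\mathbf u,\mathbf v,\mathbf m)$ of words of equal length, with $\mathbf u,\mathbf v$ binary and $\mathbf m$ over $\mathbb N_0$, which is closed under initial segments and has the following properties.*

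1. *$x\preceq y$ if and only if there is $\nu\in\mathbb N_0^{\mathbb N}$ with $(x|n,y|n,\nu|n)\in S$ for all $n$.*
2. *$(\mathbf u,\mathbf u,\mathbf m)\in S$ whenever $\mathbf u$ and $\mathbf m$ have the same length.*
3. *If $(\mathbf u,\mathbf v,\mathbf m)\in S$ and $(\mathbf v,\mathbf w,\mathbf m')\in S$, then $(\mathbf u,\mathbf w,\mathbf m+\mathbf m')\in S$.*

**Proof of Theorem 1.** Let $(g_n)$ be an enumeration of the basis of $Z_{\mathbb T}\subseteq L_p$. Given $\preceq$, take $S$ as above and define trees
$$T_x=\big\{(\mathbf u,\mathbf m)\in\mathbb T:\ (\mathbf u,\,x|n,\,\mathbf m)\in S,\ \text{where } n=|\mathbf u|\big\}.$$
Let $A_x$ be the set of indices of the basis vectors that span $Z_{T_x}$, so that $E_x=Z_{T_x}$. Whether a given index belongs to $A_x$ depends on only finitely many coordinates of $x$. Hence $x\mapsto A_x$ is continuous. Each $E_x$ is complemented in $L_p$, by unconditionality.

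Suppose that $x\preceq y$, and let $\nu$ be a witness as in property 1. By property 3, the map
$$(\mathbf u,\mathbf m)\mapsto(\mathbf u,\ \mathbf m+\nu|n),\qquad n=|\mathbf u|,$$
sends $T_x$ into $T_y$. It is injective and preserves labels and $\sqsubseteq$. Theorem 8(b) gives $E_x\le_cE_y$.

Conversely, suppose that $E_x\le_cE_y$. Property 1 says that $\operatorname{pr}(T_y)=\{x':x'\preceq y\}$, and likewise for $T_x$. By reflexivity and Theorem 8(c),
$$x\in\operatorname{pr}(T_x)\subseteq\operatorname{pr}(T_y).$$
Thus $x\preceq y$. This proves the first equivalence.

The second follows from Pełczyński's decomposition argument. Suppose that $E_x\cong E_y\oplus F$ and $E_y\cong E_x\oplus F'$. Both spaces are isomorphic to their squares by Theorem 8(a), so
$$E_x\cong E_y\oplus E_y\oplus F\cong E_y\oplus E_x\cong E_x\oplus F'\oplus E_x\cong E_y .$$
Thus $E_x\cong E_y$ exactly when each is isomorphic to a complemented subspace of the other. ∎

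**Proof of Corollary 2.** Apply Theorem 1 to the equality relation to get the antichain. For the chain, apply it to the order of $\mathbb R$, transported to $2^{\mathbb N}$ by a Borel bijection. The upper bound holds because $L_p$ is separable, so $L(L_p)$ has cardinality $2^{\aleph_0}$. ∎

**Proof of Corollary 3.** The map $A\mapsto\overline{\operatorname{span}}\{g_n:n\in A\}$ is Borel, since the set of $A$ for which this span meets a given open set is open.

Every standard Borel space is Borel isomorphic to a Borel subset of $2^{\mathbb N}$. An analytic equivalence relation on such a subset extends to one on $2^{\mathbb N}$ by adding the diagonal. Theorem 1 then gives the required reduction. Isomorphism between separable Banach spaces is an analytic equivalence relation [B], which yields $\Phi$. ∎

**Proof of Corollary 4.** For $x\in2^{\mathbb N}$, let $P_x$ be a projection of $L_p$ onto $Z_{T[x]}$, with $T[x]$ as in (12). For a nonempty set $\mathcal A\subseteq2^{\mathbb N}$, let $\mathcal I_{\mathcal A}$ be the closed ideal generated by $\{P_x:x\in\mathcal A\}$.

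Suppose that $P_y\in\mathcal I_{\mathcal A}$. Then there is an operator $R=\sum_{k=1}^mC_kP_{x_k}C_k'$, with $x_k\in\mathcal A$ and $C_k,C_k'\in L(L_p)$, such that $\|P_y-R\|<1/\|P_y\|$. The restriction of $P_yR$ to $Z_{T[y]}$ is within distance less than $1$ of the identity, so it is invertible. Put $T=T[x_1]\cup\dots\cup T[x_m]$. By Theorem 8(a) and (b),
$$Z_{T[y]}\le_cZ_{T[x_1]}\oplus\dots\oplus Z_{T[x_m]}\le_c(Z_T)^m\cong Z_T .$$
Theorem 8(c) now gives $y\in\operatorname{pr}(T)=\{x_1,\dots,x_m\}\subseteq\mathcal A$.

Hence the $2^{2^{\aleph_0}}$ ideals $\mathcal I_{\mathcal A}$ are distinct. There cannot be more, because $L(L_p)$ has cardinality $2^{\aleph_0}$. ∎

## References

[A] D. E. Alspach, *Tensor products and independent sums of $\mathcal L_p$-spaces, $1<p<\infty$*, Mem. Amer. Math. Soc. 138 (1999), no. 660.

[AT] D. E. Alspach and S. Tong, *Subspaces of $L_p$, $p>2$, determined by partitions and weights*, Studia Math. 159 (2003), 207–227.

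[B] B. Bossard, *A coding of separable Banach spaces. Analytic and coanalytic families of Banach spaces*, Fund. Math. 172 (2002), 117–152.

[BRS] J. Bourgain, H. P. Rosenthal and G. Schechtman, *An ordinal $L^p$-index for Banach spaces, with application to complemented subspaces of $L^p$*, Ann. of Math. 114 (1981), 193–228.

[FLR] V. Ferenczi, A. Louveau and C. Rosendal, *The complexity of classifying separable Banach spaces up to isomorphism*, J. London Math. Soc. 79 (2009), 323–345.

[JS] W. B. Johnson and G. Schechtman, *The number of closed ideals in $L(L_p)$*, Acta Math. 227 (2021), 103–113.

[KMS] K. Konstantos, P. Motakis and T. Speckhofer, *Bourgain–Rosenthal–Schechtman spaces in rearrangement-invariant and Hardy spaces*, arXiv:2610.13833 (2026).

[LR] A. Louveau and C. Rosendal, *Complete analytic equivalence relations*, Trans. Amer. Math. Soc. 357 (2005), 4839–4866.

[M] B. Maurey, *Théorèmes de factorisation pour les opérateurs linéaires à valeurs dans les espaces $L^p$*, Astérisque 11 (1974).

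[R] H. P. Rosenthal, *On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables*, Israel J. Math. 8 (1970), 273–303.

[S] G. Schechtman, *Examples of $\mathcal L_p$ spaces ($1<p\ne2<\infty$)*, Israel J. Math. 22 (1975), 138–147.
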